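\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\oT}{\overline{\mathcal{T}}}
\newcommand{\oF}{\overline{\mathcal{F}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ann}{\operatorname{Ann}}

\title{Homomorphisms from Higher Rank Lattices to Cluster Modular Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every homomorphism from a lattice in a simple Lie group of real rank at least two to the cluster modular group of a Jacobi-finite quiver has finite image. The theorem covers all quivers with a reddening sequence and all quivers of finite mutation type. It extends the Farb--Kaimanovich--Masur rigidity theorem from mapping class groups of marked surfaces to cluster modular groups.
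\end{abstract}

\maketitle

\section{Introduction and main results}

The \emph{cluster modular group} $\Gamma_Q$ of a quiver $Q$, introduced by Fock and Goncharov~\cite{FG}, consists of the sequences of mutations and relabelings which bring $Q$ back to itself, modulo those inducing the identity on the cluster variables. For the quiver of a triangulated surface it is essentially the mapping class group. Other quivers give the discrete symmetry groups of higher Teichm\"uller spaces and of Grassmannians. A guiding question is how much of the theory of mapping class groups survives in this generality. Ishibashi has studied the Nielsen--Thurston classification~\cite{Ish19}, presentations and generation by cluster Dehn twists~\cite{Ish20}, and Nielsen realization~\cite{Ish26} from this point of view. Presentations have been computed for several classes of finite mutation type~\cite{Ish20,GK}. For a general quiver, however, neither generators nor relations are known.

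One of the main structure theorems for mapping class groups says that a homomorphism from a higher rank lattice to a mapping class group has finite image. It is due to Kaimanovich--Masur~\cite{KM} and Farb--Masur~\cite{FM}. Analogues hold for $\operatorname{Out}(F_n)$~\cite{BW} and for hierarchically hyperbolic groups~\cite{Hae}. The proofs rest on the geometry of Teichm\"uller space, on the structure of subgroups, or on a hierarchy of hyperbolic spaces, and no such input is available for a general $\Gamma_Q$. Birational geometry does not give the answer either. The group $\Gamma_Q$ acts birationally on a torus, but so does $\operatorname{GL}_n(\Z)$, and results such as~\cite{CX} only bound the rank of the lattice in terms of the dimension.

A quiver is said to be \emph{Jacobi-finite} if it admits a potential, over $\mathbb{C}$, whose completed Jacobian algebra is finite-dimensional. Our main result is the following.

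\begin{thm}\label{thm:main}
Let $Q$ be a Jacobi-finite quiver without loops and $2$-cycles. Let $\Lambda$ be a lattice in a connected simple linear Lie group $G$ of real rank at least $2$. Then every homomorphism $\Lambda\to\Gamma_Q$ has finite image.
\end{thm}

For example, $\Gamma_Q$ contains no finite index subgroup of $\operatorname{SL}_m(\Z)$ for $m\geq3$ or of $\operatorname{Sp}_{2g}(\Z)$ for $g\geq2$, however large $Q$ is. The lattice may be cocompact or not, and $\Gamma_Q$ is not assumed to be finitely generated. The condition on the rank is needed, since the mapping class group of a once-punctured torus is a lattice of rank one. Adding frozen vertices does not affect the conclusion, because forgetting them gives a homomorphism with finite kernel \cite[Proposition~A.1]{Ish20}.

\medskip
{\bf Examples.} The hypothesis holds for the standard families of quivers.

\begin{cor}\label{cor:examples}
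The conclusion of Theorem~\ref{thm:main} holds for
\begin{enumerate}
\item every quiver with a reddening sequence, in particular acyclic quivers, the quivers of Grassmannians, and those of the moduli spaces $\mathcal{X}_{\operatorname{PGL}_m,\Sigma}$ for surfaces $\Sigma$ which are admissible in the sense of~\cite{GS};
\item every quiver of finite mutation type, including $X_6$ and $X_7$.
\end{enumerate}
\end{cor}

\begin{proof}
A quiver with a reddening sequence is Jacobi-finite, see~\cite{DK}. Such sequences are constructed in \cite{Weng} for Grassmannians and in \cite{GS} for $\mathcal{X}_{\operatorname{PGL}_m,\Sigma}$. By~\cite{Mills}, a connected quiver of finite mutation type has one unless it comes from a once-punctured closed surface or is of type $X_7$. These remaining quivers are Jacobi-finite by \cite{Lad1,Lad2}.
\end{proof}

The mapping class group of a triangulable marked surface maps with finite kernel to the cluster modular group of its triangulation. Thus Corollary~\ref{cor:examples} contains the Farb--Kaimanovich--Masur theorem for such surfaces and simple $G$, with a proof that uses no hyperbolic geometry.

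\medskip
{\bf Invariant cones.} The group $\Gamma_Q$ acts piecewise linearly on the tropical cluster variety $V=\R^n$, where $n$ is the number of vertices. Let $\cZ\subset V\setminus\{0\}$ be the closure of the union of the rays through the nonzero $g$-vectors of cluster monomials. The $E$-invariant of Derksen--Weyman--Zelevinsky gives a finite $\Gamma_Q$-invariant pairing $\bar e$ on $\cZ$, which plays the role of the intersection number (Definition~\ref{dfn:ebar}). For $\theta\in V$, put $\Ann\theta:=\{d\in\Z^n\mid \theta\cdot d=0\}$. The cluster algebraic part of the proof is the next statement.

\begin{thm}\label{thm:cones}
Let $Q$ be Jacobi-finite. There is a Borel map $\theta\mapsto D(\theta)$ from $V$ to the set of closed cones in $V$, with $\theta\in D(\theta)=D(t\theta)$ for $t>0$, which has the following properties.
\begin{enumerate}
\item Each $D(\theta)$ is simplicial, that is, generated by linearly independent vectors.
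\item Each $\gamma\in\Gamma_Q$ maps $D(\theta)$ linearly onto $D(\gamma\theta)$.
\item If $\theta,\theta'\in\cZ$ satisfy $\bar e(\theta,\theta')=0$ and $\Ann\theta=\Ann\theta'$, then $D(\theta)=D(\theta')$.
\end{enumerate}
\end{thm}

One may think of $D(\theta)$ as the cone of transverse measures on a lamination. Since $\Z^n$ has only countably many subgroups, property~(3) can replace the countability of the set of subsurfaces in the classical argument. Given an embedding $\Lambda\subset\Gamma_Q$, we attach a measure on $\cZ/\R_{>0}$ to almost every chamber of the spherical building of $G$. Measures attached to adjacent chambers turn out to be orthogonal for $\bar e$. By~(3) this produces a finite $\Lambda$-invariant family of cones. By~(1) and~(2) the lattice acts on these cones through a finite group, which contradicts an exponential growth estimate.

Several ingredients are borrowed. The cone $D(\theta)$ is the closure of a TF equivalence class in the sense of Asai~\cite{Asai}, whose description of these classes by walls underlies Lemma~\ref{lem:walls}. The $E$-invariant of cluster monomials has been studied as the $F$-invariant by Cao~\cite{Cao}. Measures with extremal Lyapunov exponent on an induced space are used as in Brown--Fisher--Hurtado~\cite{BFH}, and the use of the Weyl group follows ideas of Bader--Furman~\cite{BF}.

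We do not know whether Theorem~\ref{thm:main} holds for quivers which are not Jacobi-finite; our proof depends on the bound in Lemma~\ref{lem:e}\,(3). Exchange matrices which are not skew-symmetric are not treated.

\medskip
{\bf Organization of the paper.} Section~\ref{sec:def} recalls the tropical action and the $E$-invariant, and compares several measures of the size of a mutation loop. Theorem~\ref{thm:cones} is proved in Section~\ref{sec:cones}. In Section~\ref{sec:measure} we construct the measures attached to chambers. Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

\section{Basic definitions}\label{sec:def}

\subsection{The tropical action}
Let $Q$ be a quiver on $\{1,\dots,n\}$ without loops and $2$-cycles, and let $a_{jk}$ be the number of arrows $j\to k$. Write $[t]_+=\max(t,0)$. Let $|\cdot|$ be the $\ell^1$-norm on $V=\R^n$, and let $f_1,\dots,f_n$ be the standard basis. The mutation at $k$ induces the homeomorphism $\mu_k\colon V\to V$ given by
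\begin{equation}\label{eq:trop}
(\mu_k\theta)_k=-\theta_k,\qquad
(\mu_k\theta)_j=\theta_j+a_{kj}[\theta_k]_+-a_{jk}[-\theta_k]_+\quad(j\neq k).
\end{equation}
This is the tropicalization of the cluster $\mathcal{X}$-transformation, up to replacing $Q$ by its opposite, which does not change the group. Hence $\Gamma:=\Gamma_Q$ acts on $V$ by positively homogeneous bi-Lipschitz homeomorphisms.

Let $\cG\subset\Z^n$ be the set of $g$-vectors of cluster monomials. We use the following facts from \cite[Theorem~1.7]{DWZ2}.
\begin{itemize}
\item A cluster monomial is determined by its $g$-vector.
\item The $g$-vectors of a cluster are sign-coherent.
\item A mutation of the initial seed changes $g$-vectors by~\eqref{eq:trop}.
\end{itemize}
In particular $\Gamma$ preserves $\cG$ and $\cZ$. Put $\one=\sum_if_i\in\cG$. For $\gamma\in\Gamma$, the vectors $\gamma f_i$ are the $g$-vectors of a cluster with quiver $Q$, and $|\gamma\one|=\sum_i|\gamma f_i|$. If $\gamma\one=\one$, then $\gamma$ permutes the $f_i$. A mutation loop fixing every $f_i$ is trivial~\cite{Nak}. So the stabilizer of $\one$ has order at most $n!$, and
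\begin{equation}\label{eq:count}
\#\{\gamma\in\Gamma\mid |\gamma\one|\leq R\}\leq n!\,(2R+1)^n.
\end{equation}

\subsection{Potentials and the $E$-invariant}
We follow \cite{DWZ1,DWZ2}. For a potential $W$ on $Q$, let $J(W)$ be the completed Jacobian algebra. A \emph{module} means a finite-dimensional nilpotent representation of $Q$ satisfying the Jacobian relations. We write $S_i$ for the simple modules, and $\theta(M):=\sum_i\theta_i\dim M_i$ for $\theta\in V$.

Suppose that $W$ is nondegenerate and that $J=J(W)$ is finite-dimensional. Both properties are preserved by mutation. Each $u\in\cG$ corresponds to a decorated representation, whose underlying module we denote by $M_u$. By \cite[Sections~9 and~10]{DWZ2} there is an exact sequence
\begin{equation}\label{eq:copres}
0\to M_u\to I^0=\bigoplus_iI_i^{[-u_i]_+}\to I^1=\bigoplus_iI_i^{[u_i]_+},
\end{equation}
where $I_i$ is the injective hull of $S_i$ and the first map is an injective hull. For a module $N$ and $u,v\in\cG$, set
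\[
E(N,u):=\dim\Hom(N,M_u)+u(N),\qquad e(u,v):=E(M_u,v)+E(M_v,u).
\]

\begin{lem}\label{lem:e}
\begin{enumerate}
\item If $N'\subset N$, then $0\leq E(N',u)\leq E(N,u)\leq|u|\dim N$.
\item The function $e$ is independent of $W$, compatible with mutations, and $\Gamma$-invariant.
\item $e(u,v)\leq2\dim J\cdot|u|\,|v|$.
\item $e(f_i,v)\geq[-v_i]_+$.
\end{enumerate}
\end{lem}

\begin{proof}
By~\eqref{eq:copres}, $E(N,u)$ is the dimension of the cokernel of $\Hom(N,I^0)\to\Hom(N,I^1)$. Since $I^1$ is injective, this gives~(1). Together with $\dim M_u\leq|u|\dim J$, it gives~(3).

The number $e(u,v)$ is invariant under mutation of the quiver with potential \cite[Theorem~7.1]{DWZ2}. Mutate until $u$ is a monomial in the initial cluster. Then $M_u=0$ and $e(u,v)=u(M_v)$. The dimension vector of $M_v$ is the exponent of the top term of the $F$-polynomial, so it does not depend on $W$. This proves~(2).

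Finally, $e(f_i,v)=\dim(M_v)_i$, and the socle of $M_v$ contains $S_i^{[-v_i]_+}$. This proves~(4).
\end{proof}

\begin{dfn}\label{dfn:ebar}
For $\theta,\theta'\in\cZ$, put
\[
\bar e(\theta,\theta'):=\liminf_{(ru,\,r'u')\to(\theta,\theta')}rr'\,e(u,u'),
\]
where $u,u'\in\cG$ and $r,r'>0$. Constant sequences are allowed.
\end{dfn}

The function $\bar e$ is symmetric, lower semicontinuous, $\Gamma$-invariant, and positively homogeneous in each variable. It is \emph{finite} by Lemma~\ref{lem:e}\,(3).

\subsection{The size of a mutation loop}
Put $\|\gamma\|:=\sup_{\theta\in\cZ}|\gamma\theta|/|\theta|$. This is submultiplicative in $\gamma$.

\begin{lem}\label{lem:size}
The three quantities $\|\gamma\|$, $\|\gamma^{-1}\|$ and $|\gamma\one|$ agree up to factors bounded independently of $\gamma\in\Gamma$.
\end{lem}

\begin{proof}
Clearly $|\gamma\one|\leq n\|\gamma\|$. It suffices to show that $\|\gamma^{-1}\|\leq C|\gamma\one|$, since both inequalities can then be applied to $\gamma^{-1}$ as well.

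Let $f_i'$ be the $g$-vector of the variable obtained by mutating the initial seed at $i$. Lemma~\ref{lem:e}\,(4), applied in that adjacent seed, gives $e(f_i',v)\geq[v_i]_+$. For $u\in\cG$ we obtain
\begin{align*}
|\gamma^{-1}u|&\leq\sum_i\big(e(f_i,\gamma^{-1}u)+e(f_i',\gamma^{-1}u)\big)\\
&=\sum_i\big(e(\gamma f_i,u)+e(\gamma f_i',u)\big)
\leq2\dim J\cdot|u|\sum_i\big(|\gamma f_i|+|\gamma f_i'|\big).
\end{align*}
By the exchange relation for $g$-vectors~\cite{NZ}, the sum $\gamma f_i+\gamma f_i'$ equals $\sum_ja_{ji}\gamma f_j$ or $\sum_ja_{ij}\gamma f_j$. Hence the right-hand side is at most $C|u|\,|\gamma\one|$. The bound extends from $\cG$ to $\cZ$ by homogeneity and continuity.
\end{proof}

\section{Cones attached to tropical points}\label{sec:cones}

\subsection{Torsion classes and simplicial cones}
Let $W$ be any potential and $\theta\in V$. Define four classes of modules:
\begin{align*}
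\cT_\theta&=\{M\mid\theta>0\text{ on all nonzero quotients of }M\},\\
\oT_\theta&=\{M\mid\theta\geq0\text{ on all quotients of }M\},\\
\cF_\theta&=\{M\mid\theta<0\text{ on all nonzero submodules of }M\},\\
\oF_\theta&=\{M\mid\theta\leq0\text{ on all submodules of }M\}.
\end{align*}
Both $(\cT_\theta,\oF_\theta)$ and $(\oT_\theta,\cF_\theta)$ are torsion pairs \cite[Section~3.1]{BKT}. The modules in $\oT_\theta\cap\oF_\theta$ are called \emph{$\theta$-semistable}. They form an abelian length category, whose simple objects are called \emph{$\theta$-stable}.

\begin{dfn}
$D_W(\theta):=\{\eta\in V\mid\eta\geq0\text{ on }\oT_\theta,\ \eta\leq0\text{ on }\oF_\theta\}$.
\end{dfn}

This is a closed convex cone containing $\theta$. It depends in a Borel way on $\theta$, since only countably many finite sets of dimension vectors enter the definition.

\begin{lem}\label{lem:simplicial}
The cone $D_W(\theta)$ is simplicial.
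\end{lem}

\begin{proof}
Let $\mathcal{B}$ be the heart obtained by tilting at $(\oT_\theta,\cF_\theta)$ in the bounded derived category~\cite{HRS}. It is an abelian category with $K_0(\mathcal{B})=\Z^n$, and its objects are the extensions of an object of $\oT_\theta$ by an object of $\cF_\theta[1]$. Therefore
\[
D^+:=\{\eta\mid\eta\geq0\text{ on }\oT_\theta,\ \eta\leq0\text{ on }\cF_\theta\}
\]
is the cone of \emph{all} nonnegative additive functions on $\mathcal{B}$. It is closed. It contains no line, because each $S_i$ lies in $\oT_\theta$ or $\cF_\theta$.

We use the classical construction of the infimum of two length functions. For $\eta,\eta'\in D^+$ and $X\in\mathcal{B}$, put
\[
(\eta\wedge\eta')(X):=\inf\sum_j\min\big(\eta(X_j/X_{j-1}),\eta'(X_j/X_{j-1})\big),
\]
where the infimum runs over the finite filtrations of $X$. Refining a filtration does not increase the sum. By the Schreier refinement theorem, $\eta\wedge\eta'$ is therefore additive on short exact sequences. It belongs to $D^+$, and it is the greatest lower bound of $\eta$ and $\eta'$. Thus $D^+$ makes its linear span a vector lattice. A finite-dimensional closed cone with this property is simplicial by Yudin's theorem, see \cite[Chapter~3]{AT}.

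Finally, $D_W(\theta)$ is the face of $D^+$ consisting of the functions which vanish on the $\theta$-semistable modules.
\end{proof}

\begin{lem}\label{lem:walls}
A vector $\eta$ lies in $D_W(\theta)$ if and only if, for every $t\geq0$, it vanishes on all $(\theta+t\eta)$-semistable modules.
\end{lem}

\begin{proof}
Let $\eta\in D_W(\theta)$, and let $M$ be semistable for $\zeta=\theta+t\eta$. Then $\zeta$ is positive on the nonzero modules in $\cT_\theta$ and negative on those in $\cF_\theta$. So $M$ has no nonzero submodule in $\cT_\theta$ and no nonzero quotient in $\cF_\theta$. Hence $M$ is $\theta$-semistable and $\eta(M)=0$.

Conversely, suppose that $M\in\oT_\theta$ and $\eta(M)<0$. Take the largest $t\geq0$ with $M\in\oT_{\theta+t\eta}$. Some quotient $M''$ of $M$ satisfies $(\theta+t\eta)(M'')=0$ and $\eta(M'')<0$, and this quotient is $(\theta+t\eta)$-semistable. The case $M\in\oF_\theta$, $\eta(M)>0$ is dual.
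\end{proof}

\subsection{Invariance under the cluster modular group}
Let $W$ be nondegenerate and $(Q',W')=\mu_k(Q,W)$. We recall the reflection functors \cite{KY,Nag,Mou}. There is an equivalence of exact categories
\[
\Phi\colon\{M\mid\Hom(M,S_k)=0\}\longrightarrow\{M'\mid\Hom(S_k,M')=0\}
\]
from $J(W)$-modules to $J(W')$-modules. It replaces $\dim M_k$ by $\sum_ja_{jk}\dim M_j-\dim M_k$ and keeps the other dimensions. Thus $(\mu_k\eta)(\Phi M)=\eta(M)$ whenever $\eta_k\leq0$. The same holds with the two quivers with potential exchanged.

\begin{lem}\label{lem:mutation}
The map $\mu_k$ sends $D_W(\theta)$ linearly onto $D_{W'}(\mu_k\theta)$.
\end{lem}

\begin{proof}
We first transport stable modules. Let $M\neq S_k$ be $\zeta$-stable and suppose that $\zeta_k\leq0$. Then $\Hom(M,S_k)=0$. We claim that $\Phi M$ is semistable for $\zeta'=\mu_k\zeta$.

Let $X$ be a quotient of $\Phi M$, and let $\bar X$ be the quotient of $X$ by its largest submodule supported at $k$. Since $\zeta'_k\geq0$, we have $\zeta'(X)\geq\zeta'(\bar X)$. Both $\bar X$ and the kernel of $\Phi M\to\bar X$ lie in the image of $\Phi$. So $\bar X=\Phi(M'')$ for a quotient $M''$ of $M$, and $\zeta'(\bar X)=\zeta(M'')\geq0$. As $\zeta'(\Phi M)=0$, the claim follows.

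If $\zeta_k>0$, we argue dually with the other reflection functor. In either case we get a $\mu_k\zeta$-semistable module $M'$ such that $(\mu_k\eta)(M')=\eta(M)$ whenever $\eta_k$ is zero or has the sign of $\zeta_k$.

Now let $\eta\in D_W(\theta)$. Testing on $S_k$ shows that $\eta_k$ is zero or has the sign of $\theta_k$. Hence $\mu_k$ is linear on $D_W(\theta)$. Put $\zeta=\theta+t\eta$ with $t\geq0$, and let $M'$ be a $\mu_k\zeta$-stable $J(W')$-module.
\begin{itemize}
\item If $M'=S_k$, then $\zeta_k=0$. This forces $\eta_k=0$, so $(\mu_k\eta)(M')=0$.
\item Otherwise, transporting $M'$ back gives a $\zeta$-semistable module $M$ with $(\mu_k\eta)(M')=\eta(M)$. This number is $0$ by Lemma~\ref{lem:walls}.
\end{itemize}
By Lemma~\ref{lem:walls} again, $\mu_k\eta\in D_{W'}(\mu_k\theta)$. The reverse inclusion follows by symmetry.
\end{proof}

A mutation loop returns to the quiver $Q$, but it may change the potential. The next lemma deals with this.

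\begin{lem}\label{lem:generic}
If $Q$ is Jacobi-finite, there is a nondegenerate potential $W_0$ with $\dim J(W_0)<\infty$ such that $D_W(\theta)\subset D_{W_0}(\theta)$ for all potentials $W$ and all $\theta$.
\end{lem}

\begin{proof}
Fix a dimension vector $d$ and $\zeta\in V$. Semistability in dimension $d$ depends only on the signs of $\zeta$ on finitely many integer vectors, so we may take $\zeta$ integral. Let $Y_{d,\zeta}$ be the set of potentials which have a $\zeta$-semistable module of dimension vector $d$.

Membership in $Y_{d,\zeta}$ depends on finitely many coefficients of the potential, and it is a Zariski closed condition. Indeed, the Jacobian relations cut out a closed $\operatorname{GL}_d$-invariant subset in the product of the space of these coefficients with the variety of nilpotent semistable representations of $Q$. The latter variety has a projective good quotient~\cite{King}, so the projection of this subset to the space of coefficients is closed.

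Let $W_1$ be a potential with $N:=\dim J(W_1)<\infty$, and let $\mathfrak{m}$ be the arrow ideal. For each $r$, the condition $\dim J(W)/\mathfrak{m}^r\leq N$ is open, nonempty, and involves finitely many coefficients. Nondegeneracy follows from countably many conditions of the same kind \cite[Corollary~7.4]{DWZ1}. As $\mathbb{C}$ is uncountable, we can choose $W_0$ satisfying all these conditions and avoiding every $Y_{d,\zeta}$ which is a proper subset.

Then $\dim J(W_0)\leq N$. If $W_0$ has a $\zeta$-semistable module of dimension vector $d$, then so does every potential. The inclusion of cones follows from Lemma~\ref{lem:walls}.
\end{proof}

From now on we use the potential $W_0$ and write $D(\theta):=D_{W_0}(\theta)$.

\begin{proof}[Proof of Theorem~\ref{thm:cones}\,(1) and (2)]
Part~(1) is Lemma~\ref{lem:simplicial}. Let $\gamma\in\Gamma$. By Lemma~\ref{lem:mutation}, $\gamma$ maps $D(\theta)$ linearly onto $D_W(\gamma\theta)$ for some potential $W$ on $Q$. Hence $\gamma D(\theta)\subset D(\gamma\theta)$ by Lemma~\ref{lem:generic}. Applying this to $\gamma^{-1}$ gives equality.
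\end{proof}

\subsection{Vanishing of the pairing}

\begin{lem}\label{lem:coherent}
If $\theta,\theta'\in\cZ$ and $\bar e(\theta,\theta')=0$, then $\theta\geq0$ on $\cT_{\theta'}$.
\end{lem}

\begin{proof}
Suppose that $M\in\cT_{\theta'}$ and $\theta(M)<0$. There is $\delta>0$ such that, for all $(ru,r'u')$ close enough to $(\theta,\theta')$,
\[
ru(M)\leq-\delta,\qquad r'u'(M'')\geq\delta\dim M''\quad\text{for every quotient $M''$ of $M$}.
\]
Let $N\subset M_u$ be the sum of the images of all maps $M\to M_u$. It has a filtration by quotients of $M$, so $r'u'(N)\geq\delta\dim N$. Since $E(M,u)\geq0$, we also have
\[
\dim M\cdot\dim N\geq\dim\Hom(M,N)=\dim\Hom(M,M_u)\geq-u(M)\geq\delta/r.
\]
By Lemma~\ref{lem:e}\,(1), $e(u,u')\geq E(M_u,u')\geq E(N,u')\geq u'(N)$. Altogether $rr'e(u,u')\geq\delta^2/\dim M$, so $\bar e(\theta,\theta')>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}\,(3)]
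Let $M\in\cT_{\theta'}$, and let $M''$ be a nonzero quotient of $M$. Then $\theta(M'')\geq0$ by Lemma~\ref{lem:coherent}. Moreover $\theta(M'')\neq0$, because $\theta'(M'')\neq0$ and the annihilators agree. Hence $\cT_{\theta'}\subset\cT_\theta$. By symmetry $\cT_\theta=\cT_{\theta'}$, and so $\oF_\theta=\oF_{\theta'}$.

The $\theta$-semistable modules are the modules in $\oF_\theta$ on which $\theta$ vanishes. They therefore coincide with the $\theta'$-semistable modules. The class $\oT_\theta$ consists of the extensions of a $\theta$-semistable module by a module in $\cT_\theta$, so $\oT_\theta=\oT_{\theta'}$. Thus $D(\theta)=D(\theta')$.
\end{proof}

\section{Invariant measures for a lattice of mutation loops}\label{sec:measure}

Suppose that Theorem~\ref{thm:main} fails for a homomorphism $\Lambda\to\Gamma$. By the Margulis normal subgroup theorem~\cite{Mar}, its kernel is finite. Passing to a torsion-free subgroup of finite index, we may assume that $\Lambda$ is a torsion-free subgroup of $\Gamma$. We keep this assumption until the end of the paper.

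We use two further standard facts, for which we refer to \cite{Mar,Zim}.
\begin{itemize}
\item The group $\Lambda$ has property~(T). So it is finitely generated, and its finite index subgroups have finite abelianization.
\item Every noncompact closed subgroup of $G$ is ergodic on $G/\Lambda$ (Moore's theorem).
\end{itemize}

Fix an Iwasawa decomposition $G=KAN$, with $\fa=\operatorname{Lie}A$, and the minimal parabolic subgroup $P=Z_K(A)AN$. Conjugation by the exponential of an element of the open positive chamber $\fa^+$ expands $N$. Elements of the Weyl group are represented in $K$.

\subsection{The induced action}
Let $F\subset G$ be the preimage of a Borel Dirichlet fundamental domain for $\Lambda$ in $K\backslash G$. Thus $G=\bigsqcup_{\gamma\in\Lambda}F\gamma$ and $KF=F$. Normalize the Haar measure $m$ by $m(F)=1$. For $g\in G$ and $\omega\in F$, write
\[
g\omega=(g\cdot\omega)\,c(g,\omega),\qquad g\cdot\omega\in F,\quad c(g,\omega)\in\Lambda.
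\]
Then $c$ is a cocycle over the measure-preserving action of $G$ on $F\cong G/\Lambda$, and $c(k,\omega)=1$ for $k\in K$.

The word length of $c(g,\cdot)$ is integrable. This is clear for cocompact $\Lambda$. In general it follows from the theorem of Lubotzky--Mozes--Raghunathan~\cite{LMR} and reduction theory, see \cite[Section~2]{Sha}. Hence
\[
\ell(g):=\int_F\log\|c(g,\omega)\|\,dm(\omega)
\]
is finite. It is $K$-bi-invariant, subadditive and bounded below, and so it is locally bounded. For $b\in\fa$, put $\lambda(b):=\lim_{t\to\infty}\ell(\exp tb)/t$. This function is invariant under the Weyl group.

\begin{lem}\label{lem:positive}
We have $\lambda(b)>0$ for $b\neq0$.
\end{lem}

\begin{proof}
For $\gamma\in\Lambda$, the measure of $\{\omega\mid c(g,\omega)=\gamma\}$ is $m(gF\cap F\gamma)$. This is a matrix coefficient of two $K$-invariant unit vectors of $L^2(G)$. It is therefore at most the Harish-Chandra function $\Xi(g)$~\cite{CHH}. There are $C,\kappa>0$ with $\Xi(\exp tb)\leq Ce^{-\kappa t}$ for $t\geq0$.

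Take $0<\varepsilon<\kappa/n$. By~\eqref{eq:count}, the measure of the set where $|c(\exp tb,\omega)\one|\leq e^{\varepsilon t}$ tends to zero. Since always $|\gamma\one|\geq1$, Lemma~\ref{lem:size} gives $\lambda(b)\geq\varepsilon$.
\end{proof}

Let $\mathbb{S}=\cZ/\R_{>0}$, a compact space. The group $G$ acts on $Y=F\times\mathbb{S}$ by $g(\omega,\theta)=(g\cdot\omega,c(g,\omega)\theta)$. The function
\[
\sigma(g,(\omega,\theta)):=\log\frac{|c(g,\omega)\theta|}{|\theta|}
\]
is an additive cocycle. By Lemma~\ref{lem:size}, it satisfies $|\sigma(g,(\omega,\theta))|\leq\log\|c(g,\omega)\|+C$.

Let $\mathcal{P}$ be the set of probability measures on $Y$ which project to $m$. It is a weak-$*$ compact convex subset of the dual of $L^1(F;C(\mathbb{S}))$. Each $g\in G$ acts on it by an affine homeomorphism, and $\mu\mapsto\int\sigma(g,\cdot)\,d\mu$ is continuous.

\subsection{A measure with extremal exponent}

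\begin{prop}\label{prop:measure}
There are a $P$-invariant measure $\mu\in\mathcal{P}$ and a linear form $\chi\neq0$ on $\fa$ with the following properties.
\begin{enumerate}
\item For $b\in-\fa^+$, the functions $\frac1j\sigma(\exp jb,\cdot)$ converge in $L^1(\mu)$ to the constant $\chi(b)$ as $j\to\infty$.
\item $\chi+\chi\circ s\neq0$ for every simple reflection $s$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $a\in\fa^+$ and put $a_t=\exp ta$. Let $\mu_0=m\otimes\delta_{\one}$, and let $\mu_1$ be a limit point of the averages $\frac1T\int_0^T(a_t)_*\mu_0\,dt$ as $T\to\infty$. It is invariant under $\{a_t\}$. It is also invariant under $Z_K(A)$, since $\mu_0$ is.

For $v\in N$, the elements $v_t=a_{-t}va_t$ tend to $1$. So $m\{c(v_t,\cdot)\neq1\}\to0$, and $(v_t)_*\mu_0-\mu_0\to0$ in total variation. As $va_t=a_tv_t$, the measure $\mu_1$ is $N$-invariant. The cocycle identity and Lemma~\ref{lem:size} give
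\[
\int\sigma(a_1,\cdot)\,d\mu_1=\lim_{T\to\infty}\frac1T\int\sigma(a_T,\cdot)\,d\mu_0=\lambda(a).
\]

Consider the measures in $\mathcal{P}$ which are invariant under $\{a_t\}$, $Z_K(A)$ and $N$, and which give $\sigma(a_1,\cdot)$ the integral $\lambda(a)$. They form a nonempty compact convex set. This set is preserved by $A$, because for $z\in A$ we have
\[
\sigma(a_1,zy)-\sigma(a_1,y)=\sigma(z,a_1y)-\sigma(z,y).
\]
By the Markov--Kakutani theorem it contains a $P$-invariant measure.

For any $P$-invariant $\mu\in\mathcal{P}$, the function $\chi_\mu(b)=\int\sigma(\exp b,\cdot)\,d\mu$ is additive and locally bounded, hence linear. It satisfies $\chi_\mu\leq\lambda$. So the $P$-invariant measures with $\chi_\mu(a)=\lambda(a)$ form a nonempty closed face of the set of $P$-invariant measures in $\mathcal{P}$. Let $\mu$ be an extreme point of this face, and put $\chi=\chi_\mu$. Since $P$ is ergodic on $F$, the normalized restriction of $\mu$ to a $P$-invariant set of positive measure again lies in $\mathcal{P}$. Hence $\mu$ is $P$-ergodic. Moreover $\chi\neq0$ by Lemma~\ref{lem:positive}.

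(1) Let $z=\exp b$ with $b\in-\fa^+$. By the ergodic theorem, $\frac1j\sigma(z^j,\cdot)$ converges in $L^1(\mu)$. For $p\in P$, the elements $p_j=z^jpz^{-j}$ stay bounded, and
\[
\sigma(z^j,py)=\sigma(z^j,y)+\sigma(p_j,z^jy)-\sigma(p,y).
\]
The last two terms are bounded in $L^1(\mu)$. So the limit is $P$-invariant, and it equals the constant $\chi(b)$.

(2) For every simple reflection $s_\alpha$ we have $\chi(s_\alpha a)\leq\lambda(s_\alpha a)=\lambda(a)=\chi(a)$. Thus $\chi(\alpha^\vee)\geq0$ for all simple roots $\alpha$. If $\chi+\chi\circ s_\alpha=0$, then $\chi$ is a positive multiple of $\alpha$. The restricted root system of $G$ is irreducible of rank at least $2$, so $\alpha(\beta^\vee)<0$ for some simple root $\beta$. This is a contradiction.
\end{proof}

Disintegrate $\mu=\int_F\delta_\omega\otimes\nu_\omega\,dm(\omega)$, and extend $\nu$ to $G$ by $\nu_{\omega\gamma}:=\gamma^{-1}\nu_\omega$. Then, for each $\gamma\in\Lambda$ and $p\in P$,
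\begin{equation}\label{eq:equiv}
\nu_{h\gamma}=\gamma^{-1}\nu_h,\qquad\nu_{ph}=\nu_h\qquad\text{for almost every }h\in G.
\end{equation}
So $\nu_h$ depends only on the chamber $Ph$.

\subsection{Adjacent chambers}

\begin{prop}\label{prop:adjacent}
Let $s$ be a simple reflection. For almost every $h\in G$, the pairing $\bar e$ vanishes $\nu_h\otimes\nu_{sh}$-almost everywhere.
\end{prop}

\begin{proof}
Consider the measure $\tilde\mu=\int_F\delta_\omega\otimes\nu_\omega\otimes\nu_{s\omega}\,dm(\omega)$ on $F\times\mathbb{S}\times\mathbb{S}$. It is $A$-invariant by~\eqref{eq:equiv}, since $s$ normalizes $A$. Let $\sigma_1$ and $\sigma_2$ be the cocycle $\sigma$ evaluated on the two copies of $\mathbb{S}$. The $\Gamma$-invariance of $\bar e$ shows that the finite function $\phi(\omega,\theta,\theta')=\bar e(\theta,\theta')/(|\theta|\,|\theta'|)$ satisfies
\[
\phi(zy)=\phi(y)\exp\big(-\sigma_1(z,y)-\sigma_2(z,y)\big)\qquad(z\in A).
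\]
The set $Y'=\{\phi>0\}$ is therefore $A$-invariant. On it, $\sigma_1(z,\cdot)+\sigma_2(z,\cdot)$ is an integrable function which is a measurable coboundary. By the ergodic theorem and Poincar\'e recurrence, its integral over $Y'$ is zero.

On the other hand, $b\mapsto\int_{Y'}\sigma_1(\exp b,\cdot)\,d\tilde\mu$ is additive. By Proposition~\ref{prop:measure}\,(1), it equals $\chi(b)\tilde\mu(Y')$ on the open cone $-\fa^+$, and hence on all of $\fa$. The map $(\omega,\theta,\theta')\mapsto(s\omega,\theta')$ sends $\tilde\mu$ to $\mu$. It intertwines $z$ with $szs^{-1}$, and $\sigma_2(z,\cdot)$ with $\sigma(szs^{-1},\cdot)$. The same argument then gives $\int_{Y'}\sigma_2(\exp b,\cdot)\,d\tilde\mu=\chi(sb)\tilde\mu(Y')$.

Thus $(\chi+\chi\circ s)\,\tilde\mu(Y')=0$, and $\tilde\mu(Y')=0$ by Proposition~\ref{prop:measure}\,(2). This proves the assertion for $h\in F$. The general case follows from~\eqref{eq:equiv}.
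\end{proof}

\section{Proof of the rigidity theorem}\label{sec:proof}

We push the measures $\nu_h$ forward by the map $\theta\mapsto D(\theta)$ of Theorem~\ref{thm:cones}. This gives probability measures $D_*\nu_h$ on the set of cones.

\begin{prop}\label{prop:finite}
There is a nonempty finite $\Lambda$-invariant set $\cA_0$ of cones of the form $D(\theta)$ such that $D_*\nu_h(\cA_0)>0$ for almost every $h$.
\end{prop}

\begin{proof}
Fix a simple reflection $s$. Let $P_s=P\sqcup PsP$ be the corresponding parabolic subgroup, equipped with a probability measure $dq$ in the Haar class. For almost all $(q_1,q_2)\in P_s^2$ we can write $q_1q_2^{-1}=psp'$ with $p,p'\in P$. Putting $h'=p'q_2h$, we get from~\eqref{eq:equiv}
\begin{equation}\label{eq:pair}
(\nu_{q_2h},\nu_{q_1h})=(\nu_{h'},\nu_{sh'})\qquad\text{for almost every }h.
\end{equation}

Let $\bar\nu_h=\int_{P_s}\nu_{qh}\,dq$. By Proposition~\ref{prop:adjacent} and Fubini's theorem, for almost every $h$ the pairing $\bar e$ vanishes $\bar\nu_h\otimes\bar\nu_h$-almost everywhere. Partition $\mathbb{S}$ into countably many Borel sets according to the subgroup $\Ann\theta\subset\Z^n$. By Theorem~\ref{thm:cones}\,(3), the map $D$ is $\bar\nu_h$-almost everywhere constant on each of them. Hence there is a countable set $\mathcal{C}_h$ of cones which carries $D_*\nu_{qh}$ for almost every $q\in P_s$.

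In particular, $D_*\nu_h$ is purely atomic for almost every $h$. Let $\cA(h)$ be the nonempty finite set of its atoms of maximal mass. By~\eqref{eq:equiv} and Theorem~\ref{thm:cones}\,(2), for each $\gamma\in\Lambda$ and $p\in P$ we have almost everywhere
\[
\cA(h\gamma)=\gamma^{-1}\cA(h),\qquad\cA(ph)=\cA(h).
\]

For almost every $h$, the map $q\mapsto\cA(qh)$ takes its values in the countable set of finite subsets of $\mathcal{C}_h$. So $\cA(q_1h)=\cA(q_2h)$ holds on a set of triples $(q_1,q_2,h)$ of positive measure. By~\eqref{eq:pair}, the set $\{h\mid\cA(sh)=\cA(h)\}$ has positive measure. Up to null sets, it is invariant under $\Lambda$ on the right and under $A$ on the left. By Moore's theorem it is conull.

The elements $g\in G$ such that $\cA(gh)=\cA(h)$ for almost every $h$ form a subgroup. We have shown that this subgroup contains $P$ and all simple reflections, so it is $G$. Thus $\cA$ is almost everywhere equal to a constant $\cA_0$, which is $\Lambda$-invariant.
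\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Sigma\subset V$ be the union of the cones in $\cA_0$. By Theorem~\ref{thm:cones}\,(1) and~(2), these cones are simplicial, and $\Lambda$ permutes them by linear maps. So a subgroup $\Lambda_0$ of finite index preserves each of the cones and each of their extreme rays. It acts on these rays by homomorphisms $\Lambda_0\to\R_{>0}$, which are trivial because $\Lambda_0$ has finite abelianization. Hence $\Lambda_0$ fixes $\Sigma$ pointwise.

Every element of $\Gamma$ is bi-Lipschitz, and $\Lambda/\Lambda_0$ is finite. So there is a constant $C$ such that
\[
C^{-1}|\theta|\leq|\gamma\theta|\leq C|\theta|\qquad(\gamma\in\Lambda,\ \theta\in\Sigma).
\]
Therefore $|\sigma(g,\cdot)|\leq\log C$ for all $g\in G$ on the set $\{(\omega,\theta)\in Y\mid\theta\in\Sigma\}$. This set has positive $\mu$-measure by Proposition~\ref{prop:finite}, since $\theta\in D(\theta)$. Proposition~\ref{prop:measure}\,(1) now forces $\chi$ to vanish on the open cone $-\fa^+$. This contradicts $\chi\neq0$.
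\end{proof}

\end{document}
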